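\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumptions}[theorem]{Assumptions}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shT}{\mathcal{T}}
\newcommand{\shU}{\mathcal{U}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\mn}{\sqrt{-1}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}
\title{Classification of Hyperk\"ahler Manifolds of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that in all sufficiently large dimensions, a compact hyperk\"ahler manifold with $b_2\geq 7$ and a Lagrangian fibration over projective space is deformation equivalent to a Hilbert scheme of points on a $K3$ surface or to a generalized Kummer variety. Together with recent work on the existence of such fibrations, this classifies the compact hyperk\"ahler manifolds with $b_2\geq7$, in all dimensions at once, up to finitely many deformation types. The proof starts from the special K\"ahler metric to which the manifold collapses and recovers from it a surface in the dual projective space. It then uses the smoothness of the total space to rule out Prym varieties and nonstandard isogenies.
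\end{abstract}
\maketitle

\section{Introduction}\label{intro}
By a hyperk\"ahler manifold we mean a simply connected compact K\"ahler manifold $X$, of complex dimension $2n$, whose holomorphic two-forms are the multiples of a symplectic form $\sigma$. Up to deformation two infinite series are known \cite{Be}: the Hilbert schemes of $n\geq2$ points on a $K3$ surface, with $b_2=23$, and the generalized Kummer varieties, with $b_2=7$. There are two further examples, with $n=3$ and $n=5$ \cite{OG}. Whether there are others is the basic open problem of the subject.

Mirror symmetry suggests approaching this problem through Lagrangian fibrations $f:X\to\PP^n$. Gross, Tosatti and Zhang \cite{GTZ} proved that when the fibers shrink, the Ricci--flat metrics on $X$ collapse to a K\"ahler metric on the base minus the critical values, and they used this to describe large complex structure limits. The limit metric is special K\"ahler \cite{TZ}, and its special K\"ahler structure determines the smooth fibers up to isogeny. One would like to know which limits occur, and which manifolds lie above them. Our main result answers this in large dimensions.

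\begin{theorem}\label{main1}
There is an integer $n_0$ with the following property. Let $X$ be a hyperk\"ahler manifold of dimension $2n\geq 2n_0$, with $b_2(X)\geq7$, and let $f:X\to\PP^n$ be a Lagrangian fibration. Then $X$ is deformation equivalent to the Hilbert scheme of $n$ points on a $K3$ surface or to a generalized Kummer variety.
\end{theorem}

More precisely, $f$ deforms to a fibration whose general fiber is $\Pic^k(C)$ for a curve $C$ moving in a linear system on a $K3$ surface, or a fiber of $\Pic^k(C)\to S$ for a curve on an abelian surface $S$.

The existence of Lagrangian fibrations, which is Conjecture 2.3 of \cite{GTZ}, has now been proved by Engel--Mauri \cite{EM} and in \cite{OA1}. The base is $\PP^n$ by \cite{OA2}, which extends Hwang's theorem for smooth bases \cite{Hw}. With these results we obtain:

\begin{theorem}\label{main2}
Every hyperk\"ahler manifold of dimension at least $2n_0$ with $b_2\geq7$ belongs to one of the two known series. Outside these series there are only finitely many deformation types of hyperk\"ahler manifolds with $b_2\geq 7$, counting all dimensions together.
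\end{theorem}

We do not compute $n_0$, and we do not treat $b_2\leq6$, where no example is known. The recent preprints on which the theorems depend are listed in Section \ref{fibr}. The classification of finite simple groups enters through \cite{GS}.

Earlier classification results concern low dimensions or prescribed fibers. Markushevich \cite{Mk} treated fibrations by Jacobians of genus two. Fourfolds were studied by Debarre--Huybrechts--Macr\`i--Voisin \cite{DHMV} under a numerical hypothesis, and by Fu--Wang--Zheng \cite{FWZ1} when $b_2=23$; see the latter for other recent work on fourfolds. A sharp bound on $b_2$ is known for sixfolds \cite{FWWZ}, and a bound linear in $n$ in general \cite{FWZ2}.

The proof has two halves. In the first we study the sections of the fibration over lines in $\PP^n$. Their monodromy is finite, and a relation in cohomology shows that some of them sweep out curves in the fibers. This identifies the fibers, up to isogeny, with Jacobians or Prym varieties of curves on a surface. Here we borrow from the study of Gauss maps of subvarieties of abelian varieties \cite{We,Kr}.

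In the second half we decide which of these fibrations have a smooth total space. Singular symplectic varieties fibered by Prym varieties exist in arbitrarily large dimension. In the examples of Markushevich--Tikhomirov \cite{MT} and Arbarello--Sacc\`a--Ferretti \cite{ASF} the singularities lie over reducible curves; see also \cite{Sw}. We turn this observation into a topological obstruction, which applies to every compactification of every isogenous fibration.

Section \ref{fibr} derives Theorem \ref{main2} from Theorem \ref{main1} and collects the consequences of smoothness. Section \ref{sk} studies the special K\"ahler metric near the discriminant. The surface is constructed in Section \ref{lines} and identified in Section \ref{surface}. In Section \ref{lattice} we compare the integral structures, and in Section \ref{prym} we exclude the Prym case. Theorem \ref{main1} is proved in Section \ref{end}.

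\section{Lagrangian fibrations}\label{fibr}
In this section we reduce to a very general fibration and study its topology. We use the following results from recent preprints.
\begin{itemize}
\item[(A)] A Lagrangian fibration of a hyperk\"ahler manifold has no multiple fibers in codimension one \cite{KV}.
\item[(B)] A hyperk\"ahler manifold with $b_2\geq5$ deforms to one with a Lagrangian fibration \cite{EM,OA1}. In each dimension such manifolds form finitely many deformation types \cite{EFGMS,EM}.
\item[(C)] The base of a projective Lagrangian fibration of a hyperk\"ahler manifold is a projective space \cite{OA2}.
\end{itemize}
Only (A) is needed for Theorem \ref{main1}.

A Lagrangian fibration is equidimensional, and it deforms with $X$ as long as the pullback of an ample class stays of type $(1,1)$ \cite{Ma1,Ma3}. In particular it deforms to a projective one. So Theorem \ref{main2} follows from Theorem \ref{main1}, (B) and (C).

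From now on $f:X\to B=\PP^n$ is as in Theorem \ref{main1}, and $n$ is large. Take a very general deformation which keeps $f^*\O(1)$ and an ample class $\theta$ of type $(1,1)$. We may then make the following assumptions.

\begin{assumptions}\label{ass}
$X$ is projective of Picard number two. The transcendental Hodge structure $T\subset H^2(X,\QQ)$ has dimension at least $5$ and only scalar endomorphisms. Its integral classes project onto a dense subgroup of $H^{0,2}(X)$.
\end{assumptions}

A prime divisor which does not dominate $B$ is now proportional to $f^*\O(1)$, so a multiple of it is a pullback. Together with (A), this shows that \emph{the pullback of every prime divisor of $B$ is reduced and irreducible}. In particular $f$ has local sections in codimension one.

Over the set $B^\circ$ of regular values we have the local systems $\Lambda=H_1(X_p,\ZZ)$ and $V=H^1(X_p,\QQ)$. For $\gamma\in\Lambda$ the one-form $\lambda_\gamma=\int_\gamma\sigma$ is closed and holomorphic. Together these forms give an isomorphism $\lambda:T_{B^\circ}\to V^{1,0}$. The Albanese fibration $J=T^*B^\circ/\Lambda$ acts on the smooth fibers by Hamiltonian flows. A multisection gives an isogeny $f^{-1}(B^\circ)\to J$. Under it $\sigma$ descends to a form $\sigma_J$, which is holomorphic on every smooth projective model of $J$.

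A \emph{meridian} is a loop which goes to a general point of a component of $B\setminus B^\circ$, turns once around it and returns. If $g$ is its monodromy, we call
$$\Lambda_g=\Lambda\cap(g-1)\Lambda_\QQ$$
its \emph{vanishing lattice}.

\begin{lemma}\label{purity}
{\rm(i)} Let $W$ be a projective family over a disc, with a section. Suppose its nonzero fibers are abelian varieties with lattice $\Lambda'$ and monodromy $g$. Then $\Lambda'\cap(g-1)\Lambda'_\QQ$ maps to zero in $H_1(W,\ZZ)$.

{\rm(ii)} Let $\shU$ be $B$ or a ball in $B$. The kernel of $\Lambda\to H_1(f^{-1}(\shU),\ZZ)$ is generated by the vanishing lattices of the meridians in $\shU$. In particular, $\Lambda$ is generated by vanishing lattices.
\end{lemma}
\begin{proof}
(i) If $c=(g-1)x$ is integral, then $x$ is a torsion section over the punctured disc. Translating the given section by $x$ gives a second section, which extends over the origin by properness. The boundaries of the two discs differ by $\pm c$.

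(ii) First, $f^*\O(1)$ is primitive, by the following argument of Kamenova and Verbitsky. A root $M$ of it which is trivial on the general fiber is a pullback. Otherwise the sheaves $R^if_*M$ are generically zero, and torsion free by \cite{Ko}. Then $\chi(M)=0$, whereas an isotropic line bundle has $\chi=n+1$ \cite{Hu}.

Near a general critical value, the first homology of the total space is $\Lambda/\Lambda_g$. This follows from (i), the existence of a local section, and the invariant cycle theorem. So a character $\chi:\Lambda\to\ZZ/k$ which kills the vanishing lattices is a section of $R^1f_*\ZZ/k$ over the complement $\shU'$ of a subset of codimension two. The obstruction to lifting it lies in the kernel of $f^*$ on $H^2(\shU',\ZZ/k)=H^2(\shU,\ZZ/k)$, and this kernel is zero. Since $X$ is smooth and $f$ is equidimensional, the lift extends from $f^{-1}(\shU')$ to $f^{-1}(\shU)$. The last assertion holds because $X$ is simply connected.
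\end{proof}

\begin{lemma}\label{quot}
Let $\shT\subset\Lambda_\QQ/\Lambda$ be a subgroup of order less than $2^n$ on which the monodromy acts trivially. For each component of $B\setminus B^\circ$, with meridian $g_i$, let $\shT_i\subset\shT$ consist of the elements represented in $(g_i-1)\Lambda_\QQ$. Then the sum of the $\shT_i$ is direct.
\end{lemma}
\begin{proof}
The group $\shT$ acts on $X$ by symplectic birational translations. These fix an isotropic vector in the rank two Picard lattice. Hence they fix an ample class, and they are biregular.

Let $W\subset X$ be the preimage of a small general disc transverse to the $i$th component, and let $I$ be the subgroup generated by the stabilizers of points of $W$. Then $W/I\to W/\shT$ is unramified, so Lemma \ref{purity}(i) for $W/\shT$ gives $\shT_i\subset I$. Fixed loci are symplectic, and the commuting Hamiltonian vector fields of $f$ are tangent to them. A fixed component which dominates a divisor therefore has codimension two. Thus $\shT_i$ lies in the sum of the inertia groups of the codimension two singular loci of $X/\shT$ over the $i$th component.

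Let $Z_1,\dots,Z_s$, with $s\leq n$, be distinct codimension two components of the singular locus of $X/\shT$. It is enough to show that their inertia groups are independent, because the bound on $|\shT|$ then implies that there are fewer than $n$ such components in all.

On a $\QQ$-factorial terminalization of $X/\shT$, choose exceptional divisors $E_k$ over the $Z_k$. They have negative square for the Beauville--Bogomolov form. They are orthogonal to each other and to the pullback $\theta$ of an ample class. The Fujiki relation \cite{BL} gives $E_1^2\cdots E_s^2\,\theta^{2n-2s}\neq0$, so the $Z_k$ have a common point. At a point of $X$ above it, the inertia groups commute and act faithfully on distinct symplectic planes, so these planes are mutually orthogonal. Hence the groups are independent.
\end{proof}

\section{The special K\"ahler metric}\label{sk}
Let $\Delta$ be the union of the components of $B\setminus B^\circ$ with nontrivial monodromy. On $B\setminus\Delta$ the Hodge norm of $\lambda$ defines the special K\"ahler metric $\omega$. Up to constants,
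\begin{equation}\label{push}
\omega=f_*(\sigma\wedge\ov\sigma\wedge\theta^{n-1}),\qquad \omega^n=f_*(\sigma^n\wedge\ov\sigma^n).
\end{equation}
In this section we study $\omega$ near $\Delta$.

\begin{lemma}\label{local}
Let $(z,y)$ be coordinates at a smooth point of $\Delta=\{z=0\}$, and let $g$ be the local monodromy. Either $g$ is unipotent and $\rk\Lambda_g=1$, or $g$ has order $3$, $4$ or $6$ and $\rk\Lambda_g=2$. In these four cases put $\beta=1,\frac23,\frac34,\frac56$ respectively.

After a base change which makes $g$ unipotent, the forms $dy$ and $z^{\beta-1}dz$ frame the canonical extension of $(V^{1,0})^\vee$. For $0\neq\gamma\in\Lambda_g$, the value of $\lambda_\gamma$ at $z=0$ is $\psi_\gamma(y)z^{\beta-1}dz$, with $\psi_\gamma$ nowhere zero. If $\gamma$ is fixed by $g$, then $\lambda_\gamma$ is holomorphic.
\end{lemma}
\begin{proof}
We have $R^1f_*\O_X\cong\Omega^1_B$ by \cite{Ma2}, and this is the lower canonical extension of $V/V^{1,0}$ by \cite{Ko}. Dually, $\lambda=z^{R-1}\mu$. Here $e^{2\pi\mn R}=g$, the eigenvalues of $R$ lie in $(0,1]$, and $\mu$ is an everywhere injective holomorphic one-form with values in a fixed vector space.

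The equation $d\lambda=0$ gives $(R-1)\mu(\partial_y)=0$ on $z=0$. So $\ker(g-1)$ meets the limit Hodge filtration in dimension at least $n-1$, and in dimension exactly $n-1$ since $g\neq1$. It follows that either $g$ is a transvection, or $g$ is the identity on a symplectic summand of rank $2n-2$ and has no eigenvalue $1$ on the complement. It also follows that $\mu(\partial_z)\notin\ker(g-1)$ on $z=0$.

Let $\beta$ be the smallest eigenvalue of $R$ which occurs in this vector. It is determined by the limit Hodge structure. Then $\lambda(\partial_y)$ and $z^{1-\beta}\lambda(\partial_z)$ frame the canonical extension after base change. By \eqref{push}, $\beta$ is the log canonical threshold of $f^*\Delta$.

According to Hwang--Oguiso \cite{HO}, a reduced general singular fiber is locally the product of a smooth germ with a node, cusp, tacnode or ordinary triple point. Hence $\beta\geq\frac23$, which leaves the four cases listed. The statements on $\lambda_\gamma$ follow, because $\Lambda_g$ is the annihilator of $\ker(g-1)$.
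\end{proof}

The next lemma is close to results of Bakker \cite{Ba} and Varvak \cite{Va}.

\begin{lemma}\label{mono}
The identity component $G_V$ of the Zariski closure of the monodromy group acts irreducibly on $V_\CC$ and contains $-1$.
\end{lemma}
\begin{proof}
The local system $V$ is semisimple and has no invariants. Its monodromy is generated by meridians, and no meridian has a repeated nontrivial Jordan block. So $V_\CC$ is multiplicity free, and $E=\operatorname{End}(V)$ is commutative, hence of type $(0,0)$. As $T_B$ is simple, $E$ acts by scalars on $V^{1,0}$, so it is $\QQ$ or an imaginary quadratic field. It acts on $T\subset H^1(B^\circ,V)$, because $\sigma$ is an eigenvector. Thus $E=\QQ$. In particular $V^{1,0}$ is not flat, and the semisimple group $G_V$ is nontrivial.

If $G_V$ had several isotypic components, some meridian would move one of them. Since $\rk(g-1)\leq2$, it would exchange two components of dimension two. It would then have the eigenvalue $-1$, contrary to Lemma \ref{local}.

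So $V_\CC=W\otimes W'$, where $G_V$ acts irreducibly on $W$ and trivially on $W'$. A meridian which is not scalar on one factor has $\rk(g-1)$ at least the dimension of the other. As $n>2$, this forces $\dim W'=1$. Finally, a connected semisimple group contains $-1$ in any irreducible symplectic representation.
\end{proof}

\begin{proposition}\label{arr}
Some component of $\Delta$ is not a hyperplane.
\end{proposition}
\begin{proof}
Suppose all components are hyperplanes. Fix one of them, $\Delta_1=\{z=0\}$, and a generator $\gamma$ of $\Lambda_g$ over $\ZZ[g]$. It is unique up to a twelfth root of unity. So $\Phi=\psi_\gamma^{-12}$ is a nowhere vanishing section of $\O_{\Delta_1}(12\beta)$ away from the other hyperplanes.

We claim that $\Phi$ is locally bounded on $\Delta_1$. The Hamiltonian flow of $\lambda_\gamma$ has period one and nonconstant orbits. By Yorke's lower bound for periods of Lipschitz vector fields \cite{Yk}, $\lambda_\gamma$ is bounded below in the Fubini--Study norm. This settles the case $\beta=1$.

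Let $\beta<1$. The bundle $V/V^{1,0}$ has seminegative curvature, so the function $\log|dz|_\omega-(1-\beta)\log|z|$ is plurisubharmonic off $\Delta$. By Lemma \ref{local} it extends across $\Delta$. The Hodge norm of $\gamma$ tends to a positive constant along $\Delta_1$, so the extension equals $-\log|\psi_\gamma|$ there, up to a constant. This proves the claim.

Thus $\Phi$ is a product of at most twelve linear forms, and these have a common zero. Take affine coordinates $(z,y)$ centered at this zero, so that $\psi_\gamma(sy)=s^{-\beta}\psi_\gamma(y)$. Fix a general $y$, and consider the discs $D_s=\{(sz,sy):|z|<\varepsilon\}$ for small $s\neq0$. They meet $\Delta$ only at $z=0$, because $\Delta$ is a cone near the origin.

On $D_s$ we have $\lambda_\gamma=z^{\beta-1}(\psi_\gamma(y)+\cdots)dz$, where the bracket is a power series in $z^{1/12}$. So the $L^2$ norm of $\lambda_\gamma$ on $D_s$ is bounded below, independently of $s$. The class $\gamma$ is fixed by powers of the monodromies in $z$ and in $s$, so its Hodge norm is bounded \cite{CKS}. Hence $\int_{D_s}\omega\geq c>0$.

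On the other hand, the preimages of the lines containing the $D_s$ converge to a cycle of dimension $n+1$. This cycle gives no mass to the $n$-dimensional fiber over the origin. By \eqref{push}, $\int_{D_s}\omega\to0$, a contradiction.
\end{proof}

\begin{lemma}\label{cycle}
Let $\Delta_1$ be a component of $\Delta$ with unipotent monodromy $g$. Suppose a generator $\gamma$ of $\Lambda_g$ is fixed by the monodromy in a simply connected neighborhood $\shU$ of a Zariski open subset of $\Delta_1$. Then $\Lambda_g=(g-1)\Lambda$.
\end{lemma}
\begin{proof}
The form $\lambda_\gamma$ extends over $\shU$, and it generates a circle action on $f^{-1}(\shU)$. Since $\Lambda\to H_1(f^{-1}(\shU),\ZZ)$ is onto, an invariant K\"ahler form has a circle-valued moment map whose class on a smooth fiber is primitive.

The general fiber over $\Delta_1$ is a cycle of $[\Lambda_g:(g-1)\Lambda]$ components, glued along the fixed locus. The moment map sends these components to consecutive arcs which cover the circle once. The endpoints of the arcs are locally constant along $\Delta_1$, so the components are not permuted by the monodromy. As $f^{-1}(\Delta_1)$ is irreducible, there is only one.
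\end{proof}

\section{Sections over lines}\label{lines}
In this section we construct a surface in the dual projective space $B^\vee$. We need the following property of the Radon transform \cite{Br,Bei}, with coefficients in a field of characteristic zero or in $\ZZ/k$.
\begin{itemize}
\item[(R)] The Radon transform is an exact equivalence between perverse sheaves on a projective space and on its dual, both taken modulo constant sheaves. Its inverse is the transform in the other direction. The conormal variety of $Z$ occurs in the characteristic variety of a sheaf if and only if that of the dual variety $Z^\vee$ occurs for the transform. In characteristic zero the multiplicities agree.
\end{itemize}

Let $\Gr$ be the Grassmannian of lines in $B$. An irreducible branched cover of $\Gr$ stays irreducible over the lines through a general point, and over the lines in a general plane. Indeed, its pullback to the flag variety has no branch divisor coming from the space of points or planes, and that space is simply connected.

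Let $\ell$ be a general line. By \cite{Zu}, the $(0,2)$ part of $H^1(\ell,j_*V)$ is $H^1(\ell,\Omega^1_B|_\ell)=\CC$. It is spanned by $\ov\sigma$, which is invariant as $\ell$ moves. So the orthogonal complement $U$ of the invariant classes has type $(1,1)$, and its monodromy group $G$ is finite.

\begin{lemma}\label{biref}
The representation $U_\CC$ is nonzero and irreducible. There is an element $g\neq1$ of $G$ with $\rk(g-1)\leq2$, whose eigenvalues other than $1$ are simple.
\end{lemma}
\begin{proof}
Restrict $V$ to a general plane. By (R), the Radon transform of its intersection complex has exactly one nonconstant simple constituent, and the generic stalk of this constituent is $U$. By Proposition \ref{arr}, it is not supported on a point or a line. If it were supported on a curve of higher degree, the inverse transform would split $V$ on a finite cover, contrary to Lemma \ref{mono}. This proves the first assertion.

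Let $g$ be the monodromy of $U$ around the dual of a nonlinear component of the discriminant in the plane. By (R) and Lemma \ref{local}, $1\leq\rk(g-1)\leq2$. A repeated eigenvalue other than $1$ would be $-1$. In that case, the preimage of a line in the Galois cover acquires only nodes when the line becomes tangent to this branch curve. The corresponding meridian of $V$ would be unipotent with a vanishing lattice of rank two, which is impossible.
\end{proof}

A $G$-stable lattice of vectors $w\in U$ is represented by sections $s_w$ of $J$ over the geometric generic line \cite{Zu}. They are defined over the $G$-cover $\widetilde\Gr$ of $\Gr$. The form $s_w^*\sigma_J$ is holomorphic on a smooth model of the universal line over $\widetilde\Gr$. It is therefore the pullback of a closed two-form $\sigma_w$ on $\widetilde\Gr$.

Fix a very general $p\in B$. Let $P\cong\PP^{n-1}$ be the space of lines through $p$, let $\tilde P\to P$ be the normal $G$-cover, and let $Z\to\tilde P$ be an equivariant resolution. Write $h$ for the pullback to $Z$ of the Fubini--Study form. Evaluation at $p$ gives maps $s_w:Z\to J_p$. For $\eta\in V_{p,\CC}$ put $\eta_w=s_w^*\eta$, and extend this linearly to $w\in U_\CC$. The form $\sigma_w$ vanishes on $Z$, and its contraction with a lift of $v\in T_pB$ is $\lambda(v)_w$.

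\begin{lemma}\label{triple}
The map $V_p\otimes U\to H^1(Z,\QQ)$ is injective. Every $G$-equivariant linear map from $U_\CC$ to the span of the products $\eta_a\eta'_b\eta''_c$ in $H^3(Z,\CC)$ has the form $w\mapsto h\,\eta_w$, for a unique $\eta\in V_{p,\CC}$.
\end{lemma}
\begin{proof}
The Mumford--Tate group of $V_p$ contains $G_V$. So $J_p$ is simple, and the first map is injective or zero. If it were zero, each $s_w$ would be constant on $Z$, hence $G$-invariant, hence torsion. This is false for $w\neq0$.

The form $\sigma_w$ comes from $\widetilde\Gr$. So if $v$ is tangent to $\ell$, then $\lambda(v)_w$ vanishes at the points of $Z$ over $\ell$. As $J_p$ is simple, $s_w$ contracts every curve in a fiber of $Z\to P$. Thus $s_w$ is a morphism on $\tilde P$.

Let $E$ be the rational span of the triple products and of the classes $h\,\eta_w$. By what we have just shown, $\operatorname{Hom}_G(U,E)$ is a subquotient of $IH^3(P,U)$, where we give $U$ weight zero. The decomposition theorem \cite{Sa} for $\mathrm{Bl}_pB\to P$ makes $IH^3(P,U)$ a summand of
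$$IH^4(\mathrm{Bl}_pB,V)(1)=IH^4(B,V)(1)\oplus V_p(-1).$$
But $E$ is a quotient of a sum of copies of $V_p^{\otimes3}$. Since $-1\in G_V$ and $p$ is very general, $E$ has no constituent in common with the fixed Hodge structure $IH^4(B,V)(1)$. So $\dim\operatorname{Hom}_G(U,E)\leq2n$. The maps $w\mapsto h\,\eta_w$ already span a space of dimension $2n$, because $h$ is positive on a dense open set.
\end{proof}

\begin{proposition}\label{rankone}
For some nonzero $w\in U$, the forms $\eta_w$ with $\eta\in V_p^{1,0}$ are pointwise proportional.
\end{proposition}
\begin{proof}
It is enough to find such a $w$ in $U_\CC$. Indeed, the forms then come from a curve by the Castelnuovo--de Franchis theorem, and the cohomology of this curve meets $V_p\otimes U$ in $V_p\otimes U'$ for a nonzero rational subspace $U'$. Below we use repeatedly that a semipositive form with zero integral vanishes.

Write $U_\CC$ as induced from a primitive representation $U_1$ of a subgroup $G_1$. By Frobenius reciprocity, Lemma \ref{triple} applies to $G_1$-equivariant maps defined on $U_1$.

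\emph{Step 1.} Suppose that for some nonzero $\eta\in V_p^{1,0}$, the forms $\eta_a$ with $a\in U_1$ span at most $n-3$ dimensions at each point. Let $\kappa=\mn\sum\eta_a\wedge\ov{\eta_a}$, summed over an orthonormal basis of $U_1$. By Lemma \ref{triple} there is an endomorphism $M$ of $V_p^{1,0}$ such that
$$\kappa\,\zeta_b=h\,(M\zeta)_b\qquad(\zeta\in V_p^{1,0},\ b\in U_1)$$
in cohomology. It is self-adjoint for the inner product $\mn\int\zeta_b\,\ov{\zeta'_b}\,h^{n-2}$, and it is nilpotent because $\kappa^{n-2}=0$. So $M=0$, and $\int\kappa\,\zeta_b\ov{\zeta_b}\,h^{n-3}=0$. This gives $\eta_a\wedge\zeta_b=0$ for all $a,b,\zeta$, as required.

\emph{Step 2.} We may now assume $\dim U_1>n-3\geq10$. The element $g$ of Lemma \ref{biref} cannot move a block of this size, so we may assume it acts nontrivially on $U_1$. Its rank and eigenvalues prevent it from preserving a tensor decomposition of $U_1$, even up to permuting the factors.

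We now use a theorem of Guralnick and Saxl \cite[\S7]{GS}. A finite primitive tensor indecomposable complex linear group of degree greater than $10$, with an element satisfying $1\leq\rk(g-1)\leq2$, is up to scalars an alternating or symmetric group in its standard representation. So $U_1$ is spanned by vectors $w_0,\dots,w_s$, whose only relation is $\sum w_i=0$, and $G_1$ permutes them up to a common scalar.

Write $\zeta_i=\zeta_{w_i}$. Fix $\eta\neq0$ and put $\kappa_i=\mn\,\eta_i\wedge\ov{\eta_i}$. Let $A(\zeta)$ be the average of the classes $\kappa_i\zeta_i$. Lemma \ref{triple} gives an endomorphism $M$ with
$$\kappa_i\zeta_i-h\,(M\zeta)_i=A(\zeta)\qquad\text{for all }i.$$
Multiplying by $\ov{\zeta'_i}\,h^{n-3}$ and summing over $i$ kills the right side. This shows that $M$ is self-adjoint. If $M=0$, it also shows that $\eta_i\wedge\zeta_i=0$ for all $\zeta$, and we are done.

Otherwise let $M\zeta=c\zeta$, with $c\neq0$ and $\zeta\neq0$. Then $A(\zeta)=(\kappa_j-ch)\zeta_j$ is annihilated by $\zeta_j$, so $(\kappa_i-ch)\zeta_i\zeta_j=0$ for all $i,j$. Multiplying by $\kappa_i+ch$ gives $h^2\zeta_i\zeta_j=0$. Hence $\zeta_i\wedge\zeta_j=0$, and Step 1 applies to $\zeta$.
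\end{proof}

We view points of $B$, and tangent vectors to $B$, as linear forms on $B^\vee$.

\begin{proposition}\label{surf}
There are a smooth projective surface $S$, a holomorphic two-form $\sigma_S$ and a generically finite morphism $\varphi:S\to B^\vee$ with the following properties. For the curves $C_p=\{\varphi^*p=0\}$ there is a flat embedding $V_p\subset H^1(C_p,\QQ)$, which sends $\lambda(v)$ to $\operatorname{Res}(v\sigma_S/p)$. Moreover, $T$ is isomorphic to the smallest Hodge substructure of $H^2(S,\QQ)$ containing $\sigma_S$.
\end{proposition}
\begin{proof}
Take $w$ from Proposition \ref{rankone}, and write a line as the span of $(1,0,x)$ and $(0,1,y)$. Since $\sigma_w$ vanishes on the lines through each general point,
$$\sigma_w=\sum H_{ij}\,dx_i\wedge dy_j\qquad\text{with }H_{ij}=H_{ji}.$$
By the choice of $w$, this matrix has rank one, so locally $H_{ij}=\xi_i\xi_j$. The covector $\xi$ defines a hyperplane containing the line.

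Since $\sigma_w$ is closed, the tensors $\partial H_{ij}/\partial x_k$ and $\partial H_{ij}/\partial y_k$ are totally symmetric. So when $x$ or $y$ moves in a direction in $\ker\xi$, the derivative of $\xi$ is proportional to $\xi$. In other words, the hyperplane stays constant while the line moves inside it.

The resulting map $\widetilde\Gr\dashrightarrow B^\vee$ thus has rank at most two. The rank equals two, because a general line lies in one of these hyperplanes. Let $S$ be a smooth model of its Stein factorization.

The kernel of $\sigma_w$ is tangent to the fibers over $S$. So $s_w(\ell)(p)$ is locally constant when $p$ and the point of $S$ are fixed. The lines involved form an irreducible family, by the remark after (R) applied inside the hyperplane. Hence $s_w$ descends to a rational map from the family $\{C_p\}$ to $J$, which is nonconstant on $C_p$. The total space of this family is a projective bundle over $S$, so $\sigma_J$ pulls back to a nonzero form $\sigma_S$ on $S$. Both assertions follow.
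\end{proof}

\section{The surface}\label{surface}
In this section we identify $S$. Put $Y=\varphi(S)$ and $H=\varphi^*\O(1)$. The surface $Y$ spans $B^\vee$, since $\lambda$ is injective.

\begin{proposition}\label{struct}
The dual variety $Y^\vee$ is a hypersurface, and $S$ can be chosen so that one of the following holds.
\begin{itemize}
\item[(J)] $S$ is a $K3$ surface, or an abelian surface of Picard number one. The map $S\to Y$ is birational, $B=|H|$, and $V_p=H^1(C_p,\QQ)/H^1(S,\QQ)$.
\item[(P)] $S$ is a $K3$ surface with an antisymplectic involution $\iota$. The map $\varphi$ induces a birational map $\Sigma=S/\iota\to Y$, and $B$ is the linear system $|H|$ on $\Sigma$. The space $V_p$ is the anti-invariant part of $H^1(C_p,\QQ)$.
\end{itemize}
\end{proposition}
\begin{proof}
By (R) and Proposition \ref{surf}, $V$ corresponds to a simple summand of $R\varphi_*\QQ_S[2]$. This is the intersection complex of a local system $N$ with finite monodromy on an open subset of $Y$. The form $\sigma_S$ is $N$-isotypic. On the normalization $c$ of a general hyperplane section of $Y$,
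\begin{equation}\label{lef}
H^1(c,j_*N)=V_p\oplus IH^1(Y,N).
\end{equation}

\emph{Step 1: $N$ has rank one.} Let $r$ be its rank. Suppose $Y^\vee$ is not a hypersurface, so that $Y$ is a cone or a tangent developable.

On the corresponding ruled surface, a noncontracted irreducible curve which meets each ruling $k$ times has degree at least $(n-1)k$. For a cone this is clear. For a tangent developable, every section spans at least a hyperplane and $\deg Y\geq2n-2$, so the associated rank two bundle has minimal slope at least $n-1$.

Since $\sigma_S\neq0$, the first cohomology of $j_*N$ on a general ruling has dimension $2e\geq2$. Hence $N$ has no invariants on the ruling, and $\dim IH^1(Y,N)\leq2e$. The sum of $\rk(g-1)$ over the local monodromies on a ruling is $2r+2e$, and the vertex contributes at most $r$. So \eqref{lef} gives
$$2n+2e\geq(n-1)(r+2e)-2r,$$
which is false for $n>7$.

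Thus $Y^\vee$ is a hypersurface. The monodromy of $V$ around it is unipotent, with a vanishing lattice of rank $r$ by (R). Lemma \ref{local} gives $r=1$.

Replace $S$ by a smooth model of the cover of $Y$ defined by $N$, which has degree one or two. A superscript $-$ will denote the anti-invariant part for the covering involution $\iota$, or the whole space if the degree is one.

The residue maps $H^0(K_S+H)^-$ onto $V_p^{1,0}$, with kernel $H^0(K_S)^-$. If $\sigma'$ is in this kernel, then multiplication by $\sigma'/\sigma_S$ preserves the space of linear forms on a general $C_p$. So $\sigma'/\sigma_S$ is constant. Therefore
\begin{equation}\label{adj}
H^0(K_S)^-=\CC\,\sigma_S,\qquad H^0(K_S+H)^-=\sigma_S\cdot H^0(B^\vee,\O(1)).
\end{equation}

\emph{Step 2: $K_S\cdot H$ is bounded.} Put $q=h^{1,0}(S)^-$. Let $d$ and $g$ be the degree and genus of $c$.

If $N$ is trivial, then $p_g=1$, so $q\leq2$. We have $g=n+q$, and $d\geq2n-2$ by Clifford's theorem. Hence $K_S\cdot H\leq2q$.

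Otherwise we may take $S$ to be a double cover of a smooth surface $\Sigma$, branched along a smooth curve in $|2\shL|$. The form $\sigma_S$ defines an effective divisor $D\in|K_\Sigma+\shL|$. Put $i=h^0(c,K_\Sigma)=h^1(c,H)$. We have $g-1+H\cdot\shL=n+q$ and $d-g+1+i\geq n$, so
\begin{equation}\label{HD}
H\cdot D\leq q+i.
\end{equation}
If $i>0$, Castelnuovo's lemma gives $h^0(c,2H)\geq3h^0(c,H)-3$. We also have $h^0(c,2H)\leq\max(2d-g+1,d+1)$. These inequalities yield
\begin{equation}\label{cast}
i\leq\max\left\{\tfrac12(q+3-H\cdot\shL),\ q+4-n\right\}.
\end{equation}

We claim that $i\geq q-1$. Suppose first that the anti-invariant one-forms generate $\Omega^1_S$ at a general point. Restrict them to $C_p$ and order a basis by leading terms at that point. Their wedge products then have at least $q-1$ distinct orders of vanishing, and these products are sections of $K_\Sigma|_c$.

Otherwise, if $q\geq2$, the forms come from a fibration over a curve of genus at least $q$ on which $\iota$ acts nontrivially. A general fiber has positive genus and maps birationally into $B^\vee$, so its degree is at least $3$. The relative canonical class is pseudoeffective, so $2H\cdot D\geq3(2q-2)$. Then \eqref{HD} gives $i\geq2q-3\geq q-1$.

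The claim and \eqref{cast} give $q\leq5$ and $H\cdot D\leq9$.

\emph{Step 3: $S$ has Kodaira dimension zero.} Since $H^2\geq n-1$ is large, the Hodge index theorem shows that $S$ is not of general type. Suppose it is properly elliptic, with fibration $\pi$ and fiber $F$. Then $\operatorname{div}\sigma_S$ contains a fiber divided by its multiplicity, which we call $F_0$. It is also numerically at least $F/2$, so $j=H\cdot F$ is bounded. Let $F'=F_0\cup\iota F_0$, or $F'=F_0$ if $N$ is trivial.

For $H^2$ large there is an effective $\QQ$-divisor $\Theta\equiv H-4jF$. The multiplier ideal of $\Theta/2j$ is trivial near a general fiber, and $H-F'-\Theta/2j$ is nef and big. By Nadel vanishing, $\pi_*\O(K_S+H-F')$ has a subsheaf of full rank with no $H^1$, so it has no $H^1$ itself. The higher direct image vanishes by the relative Kawamata--Viehweg theorem. Hence $H^0(S,K_S+H)\to H^0(F',K_S+H)$ is onto, and \eqref{adj} implies
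$$H^0(F',K_S+H)^-=0.$$

Since $\chi(F_0,K_S+H)=H\cdot F_0>0$, this forces $N$ to be nontrivial and $\iota F_0=F_0$. Computing on the smallest divisor of $\Sigma$ whose pullback contains $F_0$, we find
$$\chi(F_0,K_S+H)^-\geq\chi(F_0,K_S)^-+\tfrac12H\cdot F_0.$$
For a multiple fiber, $K_S|_{F_0}$ has no cohomology. For any other fiber, $\chi(F_0,K_S)^-\geq-1$. If $j\leq2$, then $\iota$ acts trivially on the base, so $H^0(F_0,K_S)$ is anti-invariant and $\chi(F_0,K_S)^-\geq0$. In each case the right side is positive, a contradiction.

\emph{Step 4: $H$ descends to the minimal model.} This model is a $K3$ or abelian surface, and it suffices to show $K_S\cdot H=0$.

In the abelian case, $\dim T\geq5$ forces the Picard number to be one and $N$ to be trivial. Then $H$ is obtained from an ample class of large degree by imposing a cluster of base points of bounded length. These impose independent conditions by Reider's method \cite{BS}. So \eqref{adj} gives $\chi(K_S+H)=\chi(H)$, that is, $K_S\cdot H=0$.

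In the $K3$ case $q=0$, and we are done if $N$ is trivial. Otherwise suppose $H\cdot D>0$. Then $i=1$ and $H\cdot\shL\leq1$, by \eqref{HD} and \eqref{cast}. A point $x\in D\cap c$ is a base point of $|K_c+\shL|$, so $x-\shL|_c$ is effective. Then $2x$ is linearly equivalent to the branch divisor on $c$, or to $2x'$ with $x'\neq x$. So $c$ is hyperelliptic. This is impossible, since a special linear series maps $c$ birationally.

Finally, the linear systems are complete by \eqref{adj}.
\end{proof}

\section{Integral structures}\label{lattice}
So far we know $J$ only up to isogeny. In this section we locate the lattice $\Lambda$. Write $C=C_p$, and let $\varpi=1$ in case (J) and $\varpi=1-\iota$ in case (P).

A general tangent hyperplane section of $Y$ has one node. Let $\delta\in H_1(C,\ZZ)$ be the vanishing cycle of a node above it, and put $\gamma=\varpi\delta$. The meridian of $Y^\vee$ acts on $\Lambda_\QQ\subset H_1(C,\QQ)$ by
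\begin{equation}\label{PL}
x\mapsto x\pm\langle x,\delta\rangle\gamma.
\end{equation}
The classes $\gamma$ are conjugate up to sign. We scale the embedding of $\Lambda$ so that \emph{they are primitive in $\Lambda$}, and we let $\Lambda_0\subset\Lambda$ be their span.

If $S$ is abelian, then $H$ is very ample and $\Delta=Y^\vee$. Lemma \ref{purity} and the Lefschetz theorem give
\begin{equation}\label{van}
\Lambda=\Lambda_0=\ker\big(H_1(C,\ZZ)\to H_1(S,\ZZ)\big).
\end{equation}

\begin{proposition}\label{sandwich}
If $S$ is a $K3$ surface, then $\varpi H_1(C,\ZZ)\subset\Lambda\subset H_1(C,\ZZ)$.
\end{proposition}
\begin{proof}
Put $\Lambda_1=\varpi H_1(C,\ZZ)$. Let $\ov S$ be obtained from $S$ by contracting the curves of $H$-degree zero.

\emph{Step 1: the monodromy acts trivially on the finite group $\Lambda_1/\Lambda_0$.} Let $k$ annihilate this group. Choose a smooth affine open set $j:Y^\circ\to Y$ on which the rank one integral local system $N$ is defined. Every nonzero quotient of the perverse sheaf $j_!(N/k)[2]$ has support $Y$.

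Let $\mathcal F$ be the zeroth perverse cohomology of its Radon transform. The generic stalk of $\mathcal F$ is $H_1(c^\circ,N/k)$, where $c^\circ=c\cap Y^\circ$. Let $M$ be the quotient of this stalk by the kernel of the surjection $H_1(c^\circ,N)\to\Lambda_1/\Lambda_0$. Then $M$ contains $\Lambda_1/\Lambda_0$.

The vanishing cycles along $Y^\vee$ map to zero in $M$. So the image of $\mathcal F$ in the perverse direct image of $M$ is a local system near a general point of $Y^\vee$. By (R), this image corresponds to the zero quotient of $j_!(N/k)[2]$. Hence $M$ is constant.

\emph{Step 2: every character of $\Lambda_1/\Lambda_0$, pulled back to $H_1(C,\ZZ)$, comes from a cyclic cover of the smooth locus of $\ov S$.} Consider a general pencil. Apart from the members in $Y^\vee$, a singular member is cut by a general hyperplane through a special point of $Y$, or through a general tangent line to a nonlinear special curve.

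Projection from that point or line is generically finite on $Y$. Otherwise $Y$ would be a cone, or its general tangent plane would meet all tangent lines of the curve, which forces $Y\subset\PP^3$. By Bertini's theorem, these members are reduced and irreducible on $\ov S$, and they stay irreducible in any given cover.

By Step 1, the character extends over the smooth members of the pencil, and we may take it trivial on an exceptional section. It is then unramified along the irreducible members. It is unramified along the members in $Y^\vee$ because it kills their vanishing cycles. Purity of the branch locus finishes this step.

Consequently $\Lambda_1/\Lambda_0$ is a quotient of $H_1(\ov S_{\rm reg},\ZZ)$. This group has bounded order, and it is generated by the first homology groups of the links of the singular points.

\emph{Step 3: $\Lambda\subset H_1(C,\ZZ)$.} By Lemma \ref{purity}, it is enough to consider an element $x$ of the vanishing lattice of one of the irreducible members in Step 2. Such an $x$ is a rational cycle in the Milnor fibers of that member.

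By \eqref{PL} and the primitivity of $\gamma$, the pairing $\langle x,\cdot\rangle$ modulo $\ZZ$ is pulled back from a character of $\Lambda_1/\Lambda_0$. The associated cover of $\ov S$ splits over the smooth part of that member. By the irreducibility in Step 2, the cover is trivial. So $x$ is integral.

\emph{Step 4: $\Lambda_1\subset\Lambda$.} Suppose $\shT=(\Lambda+\Lambda_1)/\Lambda$ is nonzero. It is generated by the images $\shT_y$ of the homology groups of the links of the singular points $y\in\ov S$.

Let $g$ be the meridian of the hyperplane dual to $\varphi(y)$. Classes in the link come from the Milnor fiber at $y$, so $\shT_y$ is represented in $(g-1)\Lambda_\QQ$. This space is irreducible under $g$, while different Milnor fibers of an irreducible curve are independent in homology. So for each hyperplane, only one point or conjugate pair of points contributes. Lemma \ref{quot} now shows that $\shT$ is the direct sum of the groups $\shT_y$, taken over these points or pairs. Fix $y$ with $\shT_y\neq0$.

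The square of the Hodge norm of $\operatorname{Res}(v\sigma_S/p)$ is a fiber integral of $\sigma_S\wedge\ov\sigma_S$. So by Lemma \ref{local}, a general member through $y$ has log canonical threshold at least $\frac23$ on $\ov S$. At a point of type $D$ or $E$ the threshold is at most $\frac12$. Thus $y$ has the form $uv=w^{k}$, and $\shT_y$ is cyclic of some order $a$ dividing $k$. If $k\leq3$, then $a=k$.

Let $k\geq4$. The bound on the threshold forces the equation of the general member to contain the term $w$. The members with this property have a node at $y$, and they form an affine space. Lemma \ref{cycle} gives $\Lambda_g=(g-1)\Lambda$.

Let $\delta_y$ be the vanishing cycle of this node. Then $g$ acts as the $k$th power of the twist along $\delta_y$, or along $\delta_y$ and $\iota\delta_y$. The class $a\varpi\delta_y$ lies in $\Lambda_g$, and $\Lambda\subset H_1(C,\ZZ)$ by Step 3. It follows that $a=k$, except that $a=k/2$ is possible when $\iota$ fixes $y$.

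The projection $\shT\to\shT_y$ defines a cyclic cover of $\ov S$ of degree $a>1$. It is totally ramified over $y$ and its conjugate, and unramified elsewhere. Its minimal resolution is a $K3$ or abelian surface. A deck transformation of prime order is symplectic, with $k/a$ fixed points over each branch point. So it has one or two fixed points in all. But a symplectic automorphism of prime order of such a surface, if it has a fixed point, has at least three \cite{Ni}. This contradiction proves $\shT=0$.
\end{proof}

\section{Prym fibrations}\label{prym}
In this section we assume case (P) and show that it reduces to a fibration by Jacobians. Let $R\subset\Sigma$ be the branch curve. We call an irreducible curve on $\Sigma$ \emph{nonsplit} if it does not lie in $R$ and its preimage in $S$ is irreducible. Its \emph{branch points} are those of the induced double cover of its normalization.

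\begin{lemma}\label{obst}
Let $D+D'+D''\in|H|$, where $D$ and $D'$ are distinct nonsplit curves which are not contained in the effective divisor $D''$. Suppose they meet transversally at a point $x\notin D''\cup R$ at which $\Sigma\to B^\vee$ is an immersion. Then $D$ has a branch point.
\end{lemma}
\begin{proof}
Suppose not, and let $\shU\subset B$ be a small ball around this divisor. Let $D^\circ$ be obtained from $D$ by removing small neighborhoods of its singular points and of its intersections with $D'\cup D''\cup R$. The preimage of $D^\circ$ sits in the nearby smooth curves $C$. It is an unramified double cover of $D^\circ$, trivial over each boundary circle.

Cut $D^\circ$ along a closed curve $b$ dual to this cover, and take the boundary of one sheet. Applying $1-\iota$ to the resulting relation gives
$$\psi:=\tfrac12\sum_k(1-\iota)\delta_k=-(1-\iota)\tilde b,$$
where the $\delta_k$ lift the boundary circles and $\tilde b$ lifts $b$. By Proposition \ref{sandwich}, $\psi\in\Lambda$.

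Take a general disc through the center of $\shU$. Make a base change so that $f$ has a section and the curves have semistable reduction, with monodromy $g$. The $\delta_k$ are then vanishing cycles or zero, so $\psi\in(g-1)\Lambda_\QQ$. By both parts of Lemma \ref{purity}, $\psi$ lies in the sum of the vanishing lattices of the meridians in $\shU$.

Since $D$ and $D'$ are nonsplit, there is a loop $\xi$ which runs from one preimage of $x$ to the other above $D$, and returns above $D'$. We choose it to avoid all other singular points and all other boundary circles. Let $\delta_0$ lift the circle around $x$, and put $\gamma_0=(1-\iota)\delta_0$. Then
$$\langle\xi,\gamma_0\rangle=\pm2,\qquad\langle\xi,\psi\rangle=\pm1.$$

The divisors in which the node at $x$ persists form a branch of $Y^\vee$, because $\Sigma$ is immersed at $x$. The vanishing lattice of this branch is $\ZZ\gamma_0$, by our normalization. All other vanishing lattices in $\shU$ are represented by cycles disjoint from $\xi$. So $\langle\xi,\psi\rangle$ is even, a contradiction.
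\end{proof}

\begin{proposition}\label{noprym}
In case (P), $\Sigma$ is ruled by curves of $H$-degree one, the curves $C$ are hyperelliptic, and $\Lambda=2H_1(C,\ZZ)$.
\end{proposition}
\begin{proof}
The surface $\Sigma$ is rational or Enriques. Its numerical Picard lattice is unimodular of rank at most $20$, and its irreducible curves have square at least $-4$.

There are finitely many such lattices. Each has a rational polyhedral fundamental domain in its positive cone \cite{AMRT}, and this domain is cut by only finitely many hyperplanes $v^\perp$ with $-4\leq v^2<0$. So $H$ is a nonnegative integral combination of a bounded number of nef classes with bounded intersection numbers. As $H^2$ is large, one of the following holds:
\begin{itemize}
\item[(a)] $H-13A$ is nef, for some nef and big divisor $A$;
\item[(b)] $H=H_0+aF$, where $F$ is the fiber of a fibration $\Sigma\to\PP^1$ of genus zero or one, $H_0$ is nef, $H_0^2$ and $j=H\cdot F$ are bounded, and $a$ is large.
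\end{itemize}

In case (b) the data $(S,\iota,F,H_0)$ vary in a bounded family. The existence of a divisor of a given shape in $|H_0+aF|$ is a constructible condition. So it is enough to treat each member of the family separately, with $a$ as large as we like. In particular it is enough to construct the horizontal part of the divisor, and $\Sigma\to B^\vee$ may be assumed to be an immersion along a general fiber.

\emph{Case (a).} By \cite{SD}, the system $|4A|$ on $S$ embeds the contraction of the curves of $A$-degree zero. By Riemann--Roch it has at least three independent anti-invariant sections. Let $s$ be a general invariant section, and let $u$ be a general quadratic form in the anti-invariant ones.

The curve $\{s^2=u\}$ is irreducible by Bertini's theorem. It meets the fixed locus of $\iota$ only in nodes whose branches are exchanged. Its image $D\in|8A|$ is therefore nonsplit and has no branch points. Fix $D''\in|H-12A|$, and take $D$ and $D'\in|4A|$ general. This contradicts Lemma \ref{obst}.

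\emph{Case (b), genus one.} Here $S$ is birational to the pullback of $\Sigma$ by the double cover of $\PP^1$ branched at $t=0,\infty$. A general fiber maps birationally into $B^\vee$, so $j\geq3$. The class $F$ is divisible by at most $2$. By unimodularity, the generic fiber then has an equation $y^2=Q(x,t)$.

The Jacobian fibration of $\Sigma$ has Euler number $12$. It has no fiber of type $I_k^*$ at $0$ or $\infty$, since $S$ has Euler number $24$. Its quadratic twist by $t$ therefore has additive reduction at these two points, so every torsor under the twist has local sections there. By weak approximation we can choose a rational function $x(t)$ such that $Q(x(t),t)$ has odd order at $0$, at $\infty$ and at some third point. The bisection $D=\{x=x(t)\}$ is nonsplit and has no branch points.

On the generic fiber, the class $H-D$ has degree $j-2$ and does not depend on $x(t)$. If $j=3$ it is represented by a section $D'$. If $j>3$ it is represented by a general member $D'$ of a big linear system without fixed part. In both cases $D'$ is nonsplit. We may also require $D$ to meet $D'$ transversally on a general fiber. This contradicts Lemma \ref{obst}.

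\emph{Case (b), genus zero, $j\geq2$.} Now $S\to\PP^1$ is a genus one fibration. Its Jacobian fibration $E$ acts on it, and $\iota(u+v)=\iota u-v$.

Choose a nonsplit section of $\Sigma$. Its preimage $\Gamma_1\subset S$ is a double cover of $\PP^1$. By weak approximation, choose a section of $E/\pm1$ whose preimage $\Gamma_2$ is an irreducible double cover, unramified over the branch points of $\Gamma_1$. The fiber product of the normalizations is connected, and the diagonal involution acts freely on it.

The map $(u,v)\mapsto u+v$ sends this fiber product equivariantly and birationally to a curve in $S$. The image of that curve in $\Sigma$ is a nonsplit bisection $D$ without branch points. Taking for $D'$ a general fiber contradicts Lemma \ref{obst}.

\emph{Case (b), genus zero, $j=1$.} Now $C$ is hyperelliptic, and $2H_1(C,\ZZ)\subset\Lambda\subset H_1(C,\ZZ)$. We identify $H_1(C,\ZZ/2)$ with the even sets of branch points of $C$, modulo complements.

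Suppose $\Lambda\neq2H_1(C,\ZZ)$. By Lemma \ref{purity}, some vanishing lattice is nonzero modulo $2$, and it does not belong to $Y^\vee$. It gives a pair of colliding branch points, at least one of which lies on a horizontal component $R_1$ of $R$. The monodromy contains all transpositions of the branch points on $R_1$. So $\Lambda$ contains every class given by an even set of branch points on $R_1$.

Call a fiber of $\Sigma$ good if it is irreducible and meets $R$ in four distinct points. We claim that there is a nonsplit section $D$ whose branch points all lie on $R_1$ and in good fibers. Let $r$ be the degree of $R_1$ over $\PP^1$. We will choose $D$ so that near each bad fiber it approximates the image of a local section of $S$. Then $D$ has no branch point there. We also make it meet $R_1$ transversally in one good fiber, so that it is nonsplit. It remains to make $D$ meet the other horizontal components of $R$ to even order in all good fibers.

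For $r=4$ there is nothing more to do. For $r=3$ the other component is a section $x=\infty$. By strong approximation, we can choose $x(t)$ with a single pole outside the bad fibers, of even order.

For $r\leq2$ we use that the Tate--Shafarevich group of $E$ is divisible, being the Brauer group of a $K3$ surface. So there is a torsor $S'$ under $E$, with local sections everywhere, such that $2[S']=[S]$. Over the generic point, $S'\to\Sigma$ is geometrically a $(\ZZ/2)^3$-cover, with one inertia involution for each of the four branch points. Divide $S'$ by the subgroup generated by the $r$ involutions which belong to $R_1$. The quotient has genus zero, so it is rational over $\CC(t)$ by Tsen's theorem. It is unramified over $R_1$, and ramified to order two at every point over the other components. Weak approximation on this quotient gives the required $D$.

Take $D'$ to be a general fiber and $D''$ vertical. Form $D^\circ$ as in Lemma \ref{obst}, but keep the branch points of $D$ in it. The class $\psi=\sum\delta_k$ is given modulo $2$ by the branch points of $C$ lying in $D^\circ$, and these are on $R_1$. So $\psi\in\Lambda$, and the rest of the proof of Lemma \ref{obst} gives a contradiction. Hence $\Lambda=2H_1(C,\ZZ)$.
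\end{proof}

\section{The deformation type}\label{end}
By \eqref{van} and Propositions \ref{sandwich} and \ref{noprym}, we now have $B=|H|$ on a $K3$ or abelian surface $S$, and
$$J_p=\ker\big(\Pic^0(C_p)\to\operatorname{Alb}S\big).$$
Either $\varphi$ is birational onto its image, or it is a double cover of a scroll. It remains to identify $X$ among the torsors under $J$. We use Tate--Shafarevich twists, as in \cite{Mar,BKV}.

\begin{proof}[Proof of Theorem \ref{main1}]
Reglue the sets $f^{-1}(\{x_i\neq0\})$ by the time $t$ Hamiltonian flows of the forms $d\log(x_i/x_j)$. This gives a deformation $X^t\to B$ with the same Albanese fibration $J$. For small $t$ it is hyperk\"ahler.

\emph{Sections over lines.} Let $\ell$ be a general line. A choice of local sections of $f$ over $\ell$ gives a class in $H^1(\ell,\Omega^1_B|_\ell/j_*\Lambda)$, and its vanishing produces a global section. The image of this class in $H^2(\ell,j_*\Lambda)$ lies in the coinvariants of $\Lambda$.

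By translating local sections as in Lemma \ref{purity}(i), we can change this image by any element of a vanishing lattice. By Lemma \ref{purity}(ii), we can make it zero. The class then lies in the quotient of $H^1(\ell,\Omega^1_B|_\ell)=\CC$ by the image of $H^1(\ell,j_*\Lambda)$. This image is dense by Assumptions \ref{ass}. Passing to $X^t$ adds a fixed nonzero multiple of $t$ to the class. So for some small $t$, the fibration $X^t$ has a section over $\ell$.

This rational curve deforms in a family of dimension at least $2n-2$ \cite{Ra}. Sections over a fixed general line are rigid, so $X^t$ has a section $s$ over the geometric generic line. The class of $s$ pairs nontrivially with the isotropic class $f^*\O(1)$. Hence $X^t$ has an integral $(1,1)$-class of positive square, and it is projective \cite{Hu}.

\emph{The torsor.} Let $e_a$ be the base points of the pencil given by the generic line. Let $Q$ be the Picard group of its generic member modulo $\Pic S$. It is generated by the $e_a$. The relations are $\sum e_a=0$ in the birational case, and $e_a+\iota e_a=0$ in the hyperelliptic case.

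The Galois group of $\CC(\Gr)$ acts on $s$ and on the $e_a$ through a finite quotient. So there is an element $x=\sum x_ae_a$ of $Q\otimes\QQ$ such that $gs-s$ maps to $gx-x$ for every $g$. The finite quotient is generated by inertia elements. For an inertia element $g$, the section $gs-s$ vanishes along the divisor fixed by $g$.

We claim that $x\in Q$. In the birational case all transpositions of the $e_a$ occur, so all differences $x_a-x_b$ are integers.

In the hyperelliptic case, write $x$ using one point from each pair. When $e_a$ moves onto a horizontal component of the ramification curve, the inertia element exchanges $e_a$ and $\iota e_a$. So $2x_a\in\ZZ$, and $gs-s=M-2x_ae_a$ for some $M\in\Pic S$. On the fixed divisor this gives $M|_C=2x_aw$, for every Weierstrass point $w$ of a general $C$ lying on that component. Distinct Weierstrass points differ by a nonzero class of order two, so $x_a\in\ZZ$. This proves the claim.

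Lift $x$ to a divisor $\sum k_ae_a$, of degree $k$ say. Then $s-\sum k_ae_a$ is a point of the difference of the torsors $X^t$ and $\Pic^k(C)$, both pushed forward to $\ov J=\Pic^0(C)/\Pic^0(S)$. An inertia element changes this point by the class of a line bundle on $S$. At a general $p$ this class does not depend on the line through $p$, and it vanishes for the lines in a divisor. So it is zero.

The point is therefore defined over the function field of the flag variety, which is purely transcendental over $\CC(B)$. Hence the difference of the torsors is trivial over $\CC(B)$.

If $S$ is a $K3$ surface, this says that $X^t$ is birational to the relative $\Pic^k$. If $S$ is abelian, then $X^t$ and a fiber of $\Pic^k\to S$ differ by a torsor under the constant finite group $J\cap\Pic^0(S)$. Both have local sections in codimension one. Moreover $J\to\ov J$ is onto on local sections, because the N\'eron model of $\ov J$ has connected fibers along $Y^\vee$. So this finite torsor is unramified on $\PP^n$, and hence trivial.

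\emph{Conclusion.} We have shown that $X^t$ is birational to a moduli space of sheaves on a $K3$ surface, or to the Albanese fiber of such a space on an abelian surface. The Mukai vector has the form $v=(0,H,\chi)$. We may take $\chi\neq0$ and the polarization generic.

Suppose $v$ is not primitive. As $n$ is large, the space is then singular, locally factorial and terminal \cite{KLS,PR}. But birational $\QQ$-factorial terminal symplectic varieties are locally trivial deformations of each other \cite{Na,BL}, and $X^t$ is smooth. So $v$ is primitive.

The space is then a hyperk\"ahler manifold, deformation equivalent to a Hilbert scheme of points on a $K3$ surface or to a generalized Kummer variety \cite{Yo}. Birational hyperk\"ahler manifolds are deformation equivalent \cite{Hu}. So the same holds for $X^t$, and hence for $X$.
\end{proof}

\end{document}
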